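\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand\calA{\mathcal{A}}
\newcommand\calB{\mathcal{B}}
\newcommand\calC{\mathcal{C}}
\newcommand\calD{\mathcal{D}}
\newcommand\calE{\mathcal{E}}
\newcommand\calH{\mathcal{H}}
\newcommand\calO{\mathcal{O}}
\newcommand\calZ{\mathcal{Z}}
\newcommand\ocalH{\overline{\calH}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\st}{st}

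\begin{document}
\title{Integral blocks via Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Kazhdan described, by a condition on the support, the elements of the Bernstein center of a reductive $p$-adic group $G$ which are constant on Bernstein components. We prove such a description for blocks over the algebraic numbers integral at an arbitrary set $S$ of primes different from $p$; their theorem is the case $S=\emptyset$. There is no restriction on $G$ or $p$. In particular, the projector to any $\overline{\ZZ}[1/p]$-block is supported on topologically unipotent elements. We also settle their conjecture that the central elements with topologically unipotent support form an algebra: it holds for $GL_n$, and it has counterexamples in every residue characteristic.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Blocks of $\Irr(G)$}
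Let $F$ be a non-archimedean local field with residue field $\FF_q$ of characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group. We use the Haar measure which gives volume $1$ to a pro-$p$ Iwahori subgroup, so that compact open sets have volume in $\ZZ[1/p]$. Let $\calH$ be the convolution algebra of locally constant compactly supported functions $G\to\CC$.

An element $\Phi$ of the Bernstein center $\calZ(G)$ is an invariant distribution with $\Phi\star\calH\subset\calH$. It acts on each $\pi\in\Irr(G)$ by a scalar $f(\Phi)(\pi)$, and the function $f(\Phi)$ determines $\Phi$ (cf.\ \cite{BD}). We write $\calC(G)$ for the set of Bernstein components. For $B\subset\calC(G)$, let $\calE_B\in\calZ(G)$ be the projector to $B$. Braverman and Kazhdan \cite[Theorem 1.3]{BK}, completing a result of Dat \cite{Dat}, proved that $f(\Phi)$ is constant on every component exactly when $\Phi$ is supported on the set $G_c$ of compact elements (those lying in a compact subgroup).

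When the coefficients are not a field, components get glued together. Let $R\subset\CC$ be a subring containing $1/p$. Call $\Phi\in\calZ(G)$ \emph{$R$-integral} if $\Phi(h)\in R$ for every $R$-valued $h\in\calH$. These elements form an $R$-algebra, the center of the category of smooth $R[G]$-modules. An \emph{$R$-block} is a minimal non-empty subset $B\subset\calC(G)$ for which $\calE_B$ is $R$-integral. The $R$-blocks are finite and they partition $\calC(G)$ (see \ref{known}).

Throughout the paper $S$ is a set of primes with $p\notin S$. Let $R_S$ be the integral closure in $\CC$ of $\ZZ[1/\ell:\ \ell\notin S]$. We refer to $R_S$-blocks as \emph{$S$-blocks}. Thus $R_\emptyset=\overline{\QQ}$, and $R_S=\overline{\ZZ}[1/p]$ when $S$ contains all primes other than $p$.

\subsection{Sections and orbital integrals}
An \emph{$S$-element} of $G$ is an element of finite order, all prime factors of the order being in $S$. It is \emph{primary} if its order is $1$ or a prime power. There are finitely many conjugacy classes of $S$-elements. Every $g\in G_c$ is uniquely a commuting product $g_Sg_{S'}$, where $g_S$ is an $S$-element and $g_{S'}$ is a compact element of pro-order prime to $S$. The \emph{section} of an $S$-element $s$ is the open and closed set
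$$
G_S(s)=\{g\in G_c\ |\ g_S\text{ is conjugate to }s\}.
$$
When $S=\{\ell\}$ we write $\ell$ in place of $S$. Let $O_s$ be the orbital integral of $s$, normalized so that $O_1$ is the delta-distribution $\delta$ at $1$. Our main result is the following.

\begin{Thm}\label{main}
Let $\calZ_{S,bl}(G)$ be the algebra of all $\Phi\in\calZ(G)$ such that $f(\Phi)$ is constant on every $S$-block. Let $\calZ_{S,sec}(G)$ be the space of all $\Phi\in\calZ(G)$ such that $\Phi\star O_s$ is supported on $G_S(s)$ for every primary $S$-element $s$. Then
$$
\calZ_{S,sec}(G)=\calZ_{S,bl}(G).
$$
\end{Thm}

For $S=\emptyset$ the only section is $G_c$ and the $S$-blocks are the Bernstein components (see \ref{end}). So this case is the theorem of Braverman and Kazhdan, which we use in the proof. At the other extreme, when $S$ contains all primes other than $p$, the section $G_S(1)$ is the set of topologically unipotent elements, that is, of those $g$ with $g^{p^k}\to1$. Taking $s=1$ gives

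\begin{Cor}\label{support}
The projector to any $S$-block is supported on $G_S(1)$. In particular, every $\overline{\ZZ}[1/p]$-integral idempotent of $\calZ(G)$ is supported on topologically unipotent elements.
\end{Cor}

\subsection{A variant}
The finitely many distributions $O_s$ in fact control the action of $\Phi$ on the whole space $\calD^{inv}(G)$ of invariant distributions. We write $1_X$ for the characteristic function of $X$, and also for multiplication by it.

\begin{Thm}\label{variant}
If $\Phi\in\calZ_{S,bl}(G)$, then convolution with $\Phi$ on $\calD^{inv}(G)$ commutes with $1_{G_S(s)}$ for every primary $S$-element $s$. Conversely, if convolution with $\Phi\in\calZ(G)$ commutes with $1_{G_S(1)}$, then $\Phi\in\calZ_{S,bl}(G)$.
\end{Thm}

\begin{Cor}\label{char}
Two irreducible representations whose characters are proportional on $G_S(1)$ lie in the same $S$-block.
\end{Cor}

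\subsection{Topologically unipotent support}
Let $\calZ_{tunip}(G)$ be the space of central elements with topologically unipotent support. Conjecture 1.5 of \cite{BK} predicts that it is a subalgebra of $\calZ(G)$. This would follow from Theorem \ref{main} if the conditions with $s\neq1$ were redundant. Whether they are depends on the group.

\begin{Thm}\label{tunip}
\textup{(1)} Let $G=GL_n(F)$. For every $S$, an element $\Phi\in\calZ(G)$ is supported on $G_S(1)$ if and only if $f(\Phi)$ is constant on $S$-blocks. In particular, $\calZ_{tunip}(G)$ is a subalgebra of $\calZ(G)$.

\textup{(2)} Let $n>1$ be an odd divisor of $q+1$, and let $G$ be the quasi-split unramified group $SU_n$ over $F$. Then $\calZ_{tunip}(G)$ is not closed under convolution.
\end{Thm}

Such an $n$ exists whenever $q=p^2$, so the conjecture fails in every residue characteristic.

\subsection{An example}
The conjecture also fails for a split group. The finite group $G_2(\FF_3)$ has two cuspidal unipotent characters of degree $64$ \cite[\S13.9]{Car}. They differ only on elements of order $9$ \cite{Atlas}. By Proposition \ref{cusp} below, $\calZ_{tunip}(G_2(\QQ_3))$ is not an algebra.

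\subsection{Relation to earlier work}
For finite groups, the analogues of Corollary \ref{support} and Theorem \ref{variant} are classical results of Osima \cite{Os} and Brauer \cite{Br}; see also \cite{Ii}. For $p$-adic groups the closest results are \cite{BK} and \cite{Dat}. Dat also used $K_0(\calH)$ to study the denominators of central idempotents. A question which he raised there was answered by Bartels and L\"uck \cite{BL1,BL2}, and their theorem is essential in Section \ref{second}.

Integral blocks have been described explicitly for $GL_n$ \cite{Helm}, for classical groups \cite{HKSS}, in depth zero \cite{DaL}, and for tame groups with $p$ not too small \cite{DF}. These descriptions rest on types or on systems of idempotents on the building. The support of the projectors to bounded depth was found in \cite{BKV} from an explicit formula. Theorems \ref{main} and \ref{variant} require no construction of the blocks, and they apply to wildly ramified groups and to small $p$.

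The proof has two halves. To go from blocks to supports, we raise an element of $\calH$ to a large $\ell$-power and count orbits of a cyclic group. This device comes from the study of idempotents in group rings (cf.\ \cite{Cl,Ku}). To go back, we build from Steinberg characters a combination of the $O_s$ which is integral on $K_0(\calH)$. This is a form of the Frobenius congruence; for discrete groups, congruences of this kind are due to Brown \cite{Bro}.

We do not know whether an \emph{idempotent} supported on $G_S(1)$ must be $R_S$-integral for general $G$. For finite groups and one prime, this is a conjecture of Harada \cite{Ha}.

\section{Proof of Theorems \ref{main} and \ref{variant}: from blocks to supports}

\subsection{The cocenter}
Let $[h]$ be the class of $h\in\calH$ in $\ocalH=\calH/[\calH,\calH]$. The dual of $\ocalH$ is $\calD^{inv}(G)$. If $X\subset G$ is open, closed and invariant under conjugation, then $1_X$ acts on $\ocalH$. For a compact open subgroup $N$ put $e_N=1_N/\vol(N)$, and let $\delta_g$ be the delta-distribution at $g$.

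Let $\check h$ and $\check\Phi$ be the images of $h$ and $\Phi$ under $g\mapsto g^{-1}$. For $\Phi\in\calZ(G)$ and $T\in\calD^{inv}(G)$ we have
$$
(\Phi\star T)(h)=T(\check\Phi\star h),\qquad \Phi(h)=(\Phi\star\check h)(1),\qquad f(\check\Phi)(\pi)=f(\Phi)(\pi^\vee).
$$
If $\Phi$ is $R$-integral, then so is $\check\Phi$, and convolution with $\Phi$ preserves $R$-valued functions.

\subsection{Compact elements}\label{compact}
Let $\calB$ be the reduced building of $G$. For a facet $\sigma$, let $N_\sigma$ be the pro-$p$ radical of its parahoric subgroup. Let $K_\sigma$ be the stabilizer of $\sigma$ in the subgroup generated by all compact subgroups of $G$. Then $K_\sigma$ is compact and open, and $N_\sigma$ is an open normal subgroup of it. Every compact subgroup lies in some $K_\sigma$, and the $K_\sigma$ form finitely many conjugacy classes. In particular $G_c$ is open. It is also closed, being defined by the absolute values of the eigenvalues in a faithful representation.

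Let $K$ be a compact open subgroup and $N\subset K$ an open normal pro-$p$ subgroup. By the Schur--Zassenhaus theorem, a subgroup of $K/N$ of order prime to $p$ lifts isomorphically to $K$, and the lift is unique up to $N$-conjugacy. This has three consequences.

\smallskip
a) The conjugacy classes of $S$-elements in $K$ and in $K/N$ correspond bijectively.

b) For an $S$-element $s\in K$ the centralizers satisfy $C_K(s)/C_N(s)=C_{K/N}(sN)$.

c) Each coset of $N$ in $K$ lies in a single section.

\smallskip
\noindent
So $G$ has finitely many classes of elements of finite order prime to $p$, and the sections form a finite partition of $G_c$ into open and closed sets. An $S$-element $s$ is semisimple. Its conjugacy class is closed and its centralizer $G_s$ is unimodular, so $O_s$ is defined once a Haar measure $\vol_s$ on $G_s$ is chosen.

A compact open subset of $G_c$ is a finite disjoint union of compact open pieces, each contained in some $K_\sigma$. Hence we also have:

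\smallskip
d) An $R$-valued $h\in\calH$ supported on $G_c$ is an $R$-linear combination of functions $1_{gN}$, where $N$ is an open pro-$p$ subgroup normalized by $g$, and $gN$ lies in the support of $h$.

\subsection{Three known results}\label{known}
We shall use the following facts.

\smallskip
1) (\cite[Section 2]{Dat} and \cite[Theorems 1.3 and 2.2]{BK}.) An element $\Phi\in\calZ(G)$ is supported on $G_c$ if and only if $f(\Phi)$ is constant on components. In that case its action on $\ocalH$ commutes with $1_{G_c}$.

2) (\cite{BKV}; cf.\ also \cite{MS}.) For an integer $r\geq0$, let $\Phi_r$ be the projector to the representations of depth $\leq r$. For each $h\in\calH$, the function $\Phi_r\star h$ is a finite sum of terms $\pm e_{G_{x,r+}}\star h$, where $x\in\calB$ and $G_{x,r+}$ is the Moy--Prasad subgroup.

3) (\cite[Theorems A and C]{He}.) The group $G$ is a disjoint union of sets $G(\nu)$, each of which is the union of the conjugates of a compact open set $X_\nu$. Let $I_m$ be the $m$-th congruence subgroup of a fixed Iwahori subgroup. Then every $I_m$-biinvariant $\ZZ[1/p]$-valued element of $\calH$ is congruent modulo $[\calH,\calH]$ to a sum of functions of the same kind, each supported on some $X_\nu$.

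\smallskip
\noindent
By 2), $\Phi_r$ is $\ZZ[1/p]$-integral. It involves finitely many components, and each component is involved for large $r$. The sets $B$ with $\calE_B$ integral over $R$ are closed under complements and finite intersections. So the $R$-blocks are indeed finite and partition $\calC(G)$.

For each prime $\ell\neq p$, fix an isomorphism of $\CC$ with an algebraic closure of $W(\overline{\FF}_\ell)[1/\ell]$, and let $\calO_\ell\subset\CC$ be the resulting ring of integers. It is a valuation ring with residue field $\overline{\FF}_\ell$, and $\bigcap_n\ell^n\calO_\ell=0$. It contains $R_S$ whenever $\ell\in S$.

\begin{Lem}\label{separated}
Let $\Lambda\subset\ocalH$ be the set of classes of $\calO_\ell$-valued functions supported on $G_c$. Then $\bigcap_n\ell^n\Lambda=0$.
\end{Lem}

\begin{proof}
Let $v$ lie in the intersection, and choose $r$ with $\Phi_r\star v=v$. Then $v\in\ell^n(\Phi_r\star\Lambda)$ for all $n$. A finitely generated $\calO_\ell$-submodule of $\ocalH$ is torsion-free, hence free. So it suffices to show that $\Phi_r\star\Lambda$ lies in such a submodule.

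Choose $m$ such that every $G_{x,r+}$ contains a conjugate of $I_m$. Let $\Lambda_m\subset\ocalH$ be the set of classes of $I_m$-biinvariant $\calO_\ell$-valued functions. Since $[e_N\star h]=[e_N\star h\star e_N]$, fact 2) gives $\Phi_r\star\Lambda\subset\Lambda_m$. By 1) we then have $\Phi_r\star\Lambda\subset1_{G_c}\Lambda_m$. The set $G_c$ is the union of the conjugates of finitely many compact sets, so it meets only finitely many $G(\nu)$. By 3), the module $1_{G_c}\Lambda_m$ is finitely generated.
\end{proof}

\begin{Prop}\label{brauer}
Let $e\in\calZ(G)$ be an $\calO_\ell$-integral idempotent. Then its action on $\ocalH$ commutes with $1_{G_\ell(s)}$ for every $\ell$-element $s$.
\end{Prop}

\begin{proof}
Since $e$ commutes with $1_{G_c}$, it is enough to show that $e$ preserves each summand $1_{G_\ell(s)}\ocalH$ of $1_{G_c}\ocalH$. By \ref{compact} d), this summand is spanned by the classes of functions $\delta_g\star e_N$, where $g_\ell=s$ and $N$ is an open pro-$p$ subgroup normalized by $g$. Write $g=sy$ and put
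$$
a=e\star\delta_y\star e_N,\qquad Y=G_c\setminus G_\ell(s).
$$
We must prove that $1_Y[\delta_s\star a]=0$. By Lemma \ref{separated}, it suffices to show that this class lies in $\ell^n\Lambda$ for each $n\geq1$.

The function $a$ is $\calO_\ell$-valued and invariant under conjugation by $s$. The order of $y$ modulo $N$ is prime to $\ell$, so there are arbitrarily large powers $M$ of $\ell$ with $a^{\star M}=a$. Choose one such that $M/\ell^n$ is an integer divisible by the order of every $\ell$-element of $G$. Define $\mu:G^M\to G$ and $\rho:G^M\to G^M$ by
$$
\mu(x_1,\dots,x_M)=sx_1\cdots x_M,\qquad
\rho(x_1,\dots,x_M)=(x_2,\dots,x_M,sx_1s^{-1}).
$$
The map $\rho^M$ is conjugation by $s$ in each coordinate, so $\rho$ generates a finite cyclic $\ell$-group $C$. The elements $\mu(\rho x)$ and $\mu(x)$ are conjugate.

Integration along the fibers gives a map $\mu_*:C_c^\infty(G^M)\to\calH$. It preserves $\calO_\ell$-valued functions, and $\mu_*(a_1\otimes\dots\otimes a_M)=\delta_s\star a_1\star\dots\star a_M$. We claim that
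\begin{equation}\label{rotation}
[\mu_*\rho_*\phi]=[\mu_*\phi]\qquad\text{for all }\phi\in C_c^\infty(G^M).
\end{equation}
Indeed, for $\phi=a_1\otimes\dots\otimes a_M$ put $u=\delta_s\star a_2\star\dots\star a_M$ and $w=\delta_s\star a_1\star\delta_{s^{-1}}$. Then the two sides are $[u\star w]$ and $[w\star u]$.

Now take $\phi=(1_Y\circ\mu)\cdot a^{\otimes M}$. This function is $C$-invariant and $\calO_\ell$-valued, and $\mu_*\phi=1_Y(\delta_s\star a)$. Let $Z$ be its support, a compact open set which we may assume to be non-empty.

The map $\rho^{\ell^n}$ has no fixed point on $Z$. To see this, suppose that it fixes $x\in G^M$. Then $\rho^M$ fixes $x$, so every $x_i$ commutes with $s$. The sequence $(x_i)$ therefore has period $\ell^n$, and
$$
\mu(x)=sz^{M/\ell^n},\qquad\text{where } z=x_1\cdots x_{\ell^n}\in G_s.
$$
If $\mu(x)$ is compact, then so is $z$. By the choice of $M$, the element $z^{M/\ell^n}$ then has trivial $\ell$-part, and $\mu(x)\in G_\ell(s)$. In either case $\mu(x)\notin Y$.

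Let $C'=\langle\rho^{\ell^n}\rangle$. The subgroups of $C$ are totally ordered, so all stabilizers of points of $Z$ lie in $C'$. Hence $C/C'$, which has order $\ell^n$, acts freely on the profinite space $Z/C'$. Such an action has an open and closed fundamental domain; let $Z_0\subset Z$ be its preimage. Then $\phi=\sum_{i=0}^{\ell^n-1}\rho_*^i(1_{Z_0}\phi)$, and \eqref{rotation} gives
$$
1_Y[\delta_s\star a]=\ell^n[\mu_*(1_{Z_0}\phi)]\in\ell^n\Lambda,
$$
as required.
\end{proof}

\subsection{Several primes}\label{several}
Let $\calZ'_S(G)$ consist of those $\Phi$ for which $f(\Phi)$ is constant on components, and on $\calO_\ell$-blocks for every $\ell\in S$. Since $R_S\subset\calO_\ell$, we have $\calZ_{S,bl}(G)\subset\calZ'_S(G)$.

Let $\Phi\in\calZ'_S(G)$ and $\ell\in S$. On any given element of $\calH$, the element $\check\Phi$ acts as a finite linear combination of the idempotents $\check\calE_B$, where $B$ runs over $\calO_\ell$-blocks. So by Proposition \ref{brauer} it commutes on $\ocalH$ with every $1_{G_\ell(t)}$. It also commutes with $1_{G_c}$. For a primary $S$-element $s$ we have
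$$
G_S(s)=G_c\cap\bigcap_{\ell\in S}G_\ell(s_\ell),
$$
and all but finitely many terms are equal to $G_c$. Passing to the dual of $\ocalH$, we obtain

\begin{Cor}\label{half}
For $\Phi\in\calZ'_S(G)$, convolution with $\Phi$ on $\calD^{inv}(G)$ commutes with $1_{G_S(s)}$ for every primary $S$-element $s$. In particular,
$$
\calZ_{S,bl}(G)\subset\calZ'_S(G)\subset\calZ_{S,sec}(G).
$$
\end{Cor}

\section{Proof of Theorems \ref{main} and \ref{variant}: from supports to blocks}\label{second}

\subsection{Steinberg characters}
Let $d=\dim\calB$, and write $\sigma\leq\tau$ if the facet $\sigma$ lies in the closure of $\tau$. Consider the integral $d$-chains formed from oriented chambers $C\geq\sigma$. Let $\St_\sigma$ be the group of those whose boundary has coefficient zero at every $(d-1)$-dimensional facet $\tau\geq\sigma$. The stabilizer of $\sigma$ acts on $\St_\sigma$, and $N_\sigma$ acts trivially. Let $\st_\sigma$ be the character of this action.

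The facets $\tau>\sigma$ form the Tits building of the reductive quotient at $\sigma$. The Solomon--Tits theorem \cite{So} therefore gives the following basis. Let $C\geq\sigma$ be a chamber and $A$ an oriented apartment containing it. Let $[A]_\sigma$ be the sum of the chambers of $A$ which are $\geq\sigma$. Then the elements $n[A]_\sigma$, for $n\in N_C/N_\sigma$, form a $\ZZ$-basis of $\St_\sigma$.

\begin{Lem}\label{weight}
Let $s\in G$ have finite order prime to $p$. Then the number
$$
c_s=\st_\sigma(s)\,\vol_s(G_s\cap N_\sigma)
$$
is the same for all facets $\sigma$ stable under $s$. Moreover $c_1=1$.
\end{Lem}

\begin{proof}
A facet is stable under $s$ exactly when it meets the convex set $\calB^s$. So it suffices to compare two stable facets $\sigma\leq\tau$. Choose a chamber $C\geq\tau$ and an apartment $A$ containing it. Then $N_\sigma\subset N_\tau$ are normal subgroups of $N_C$. Put $U=N_\tau/N_\sigma$.

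Discarding the chambers which are not $\geq\tau$ defines a map $\St_\sigma\to\St_\tau$. It commutes with $s$ and with $N_C$, and it sends $[A]_\sigma$ to $[A]_\tau$. The bases above show that it identifies $\St_\tau$ with the $U$-coinvariants of $\St_\sigma$, and that the ranks differ by the factor $|U|$.

Tensor with $\ZZ_p$. As the order of $s$ is prime to $p$, the map then has an $s$-equivariant section. This section induces a homomorphism of $U\rtimes\langle s\rangle$-modules
$$
\ZZ_p[U]\otimes\St_\tau\longrightarrow\ZZ_p\otimes\St_\sigma,
$$
where $s$ acts on $U$ by conjugation. It is onto by Nakayama's lemma for the local ring $\ZZ_p[U]$, and hence bijective by comparison of ranks. Taking traces gives $\st_\sigma(s)=|U^s|\st_\tau(s)$. By \ref{compact} b), applied to $N_\sigma\subset\langle s\rangle N_\tau$, we have $|U^s|=[G_s\cap N_\tau:G_s\cap N_\sigma]$. This proves the first assertion. For the second, take $\sigma$ to be a chamber.
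\end{proof}

\subsection{An integral distribution}
Summing over the conjugacy classes of all $S$-elements, we define
$$
D_S=\sum_sc_sO_s=\delta+\sum_{s\neq1}c_sO_s.
$$
Let $K$ be a compact open subgroup and $\chi$ the character of a finite-dimensional smooth representation of $K$. Extend $\chi$ by zero and put $[K,\chi]=[\chi]/\vol(K)\in\ocalH$. Let $L\subset\ocalH$ be the subgroup generated by all these classes.

\begin{Prop}\label{frobenius}
$D_S(L)\subset R_S$.
\end{Prop}

\begin{proof}
The class $[K,\chi]$ does not change when $\chi$ is induced to a larger compact open subgroup. So we may assume that $K=K_\sigma$. Put $N=N_\sigma$ and $\Gamma=K/N$. We have
$$
O_s([K,\chi])=\sum_{x\in K\backslash G/G_s}\frac{\chi(xsx^{-1})}{\vol_s(G_s\cap x^{-1}Kx)}.
$$
In a term with $t=xsx^{-1}\in K$, compute $c_s$ by means of the facet $x^{-1}\sigma$. This gives $c_s=\st_\sigma(t)\vol_s(G_s\cap x^{-1}Nx)$. Therefore
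$$
D_S([K,\chi])=\sum_t\frac{\chi(t)\st_\sigma(t)}{[C_K(t):C_N(t)]},
$$
where $t$ runs over the $K$-conjugacy classes of $S$-elements of $K$.

Define a class function $\psi$ on $\Gamma$ by $\psi(tN)=\chi(t)\st_\sigma(t)$ for $S$-elements $t\in K$, and by $\psi=0$ away from the $S$-elements of $\Gamma$. By \ref{compact} a) and b), it is well defined, and the last sum is the inner product $\langle\psi,1\rangle_\Gamma$.

Let $m$ be the largest divisor of $|\Gamma|$ prime to $S$. A nilpotent subgroup of $\Gamma$ has the form $A_1\times A_2$, where $A_1$ consists of $S$-elements and $|A_2|$ divides $m$. Since $A_1$ lifts to $K$, the restriction $\psi|_{A_1}$ is a character. The restriction of $m\psi$ to $A_1\times A_2$ is the product of $\psi|_{A_1}$ with $m/|A_2|$ times the regular character of $A_2$. By Brauer's characterization of characters, $m\psi$ is a virtual character of $\Gamma$. Hence $\langle\psi,1\rangle_\Gamma\in\frac1m\ZZ\subset R_S$.
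\end{proof}

\subsection{The theorem of Bartels and L\"uck}\label{BL}
By \cite{BL1} and \cite[Theorem 1.1]{BL2}, the Grothendieck group $K_0(\calH)$ of finitely generated projective smooth representations is generated by the representations $\ind_K^G\tau$, with $K$ compact open and $\tau$ finite-dimensional.

Let $\rk:K_0(\calH)\to\ocalH$ be the rank map, which sends the module defined by an idempotent matrix to the class of its trace. Then $\rk(\ind_K^G\tau)=[K,\chi]$, where $\chi$ is the character of $\tau^\vee$. So the image of $\rk$ is $L$. For an idempotent $e\in\calZ(G)$ we have $e\star\rk(P)=\rk(eP)$. Thus \emph{$L$ is stable under all idempotents of $\calZ(G)$}.

This leads to a criterion for integrality.

\begin{Prop}\label{criterion}
Let $R\subset\CC$ be a ring containing $R_S$, and let $\Phi\in\calZ(G)$. Assume that $\Phi$ is supported on $G_S(1)$, that $\Phi\star O_s$ vanishes on $G_S(1)$ for every $S$-element $s\neq1$, and that $f(\Phi)$ takes values in $R$. Then $\Phi$ is $R$-integral.
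\end{Prop}

\begin{proof}
By \ref{known}, the function $f(\Phi)$ is constant on components. So on each element of $\ocalH$ the element $\check\Phi$ acts as a finite $R$-linear combination of idempotents. By \ref{BL} it preserves the $R$-span $RL$ of $L$.

By \ref{compact} d), it suffices to evaluate $\Phi$ on $h=1_{gN}$, where $gN\subset G_S(1)$ and $g$ normalizes the open pro-$p$ subgroup $N$. Put $K=\langle g\rangle N$. Summing over the characters $\lambda$ of the cyclic group $K/N$, we have
$$
[h]=\vol(N)\sum_\lambda\lambda(g)^{-1}[K,\lambda]\in RL.
$$
The hypothesis on the $\Phi\star O_s$ and Proposition \ref{frobenius} now give
$$
\Phi(h)=(\Phi\star D_S)(h)=D_S(\check\Phi\star h)\in D_S(RL)\subset R,
$$
which proves the proposition.
\end{proof}

\subsection{End of the proof of Theorem \ref{variant}}\label{end}
The first assertion is contained in Corollary \ref{half}. For the converse, let $\calA$ be the algebra of all $\Phi\in\calZ(G)$ which commute with $1_{G_S(1)}$ on $\calD^{inv}(G)$. Applying this property to the distributions $O_s$, we see that every $\Phi\in\calA$ satisfies the first two hypotheses of Proposition \ref{criterion}. In particular $f(\Phi)$ is constant on components.

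Let $B$ be an $S$-block. Then $\calE_B\in\calA$ by Corollary \ref{half}. So $\calA\star\calE_B$ is a subalgebra of $\calA$ which embeds in the algebra of functions on the finite set $B$. It is therefore spanned by its idempotents. By Proposition \ref{criterion} these are $R_S$-integral, hence equal to $0$ or $\calE_B$. Thus $\calA\star\calE_B=\CC\,\calE_B$, and $\calA\subset\calZ_{S,bl}(G)$.

Since $\calZ'_S(G)\subset\calA$, we have also shown that
\begin{equation}\label{local}
\calZ_{S,bl}(G)=\calZ'_S(G).
\end{equation}
For $S=\emptyset$ this says that the $S$-blocks are the components.

\subsection{End of the proof of Theorem \ref{main}}
Let $\Phi\in\calZ_{S,sec}(G)$. It is supported on $G_c$, so $f(\Phi)$ is a function on $\calC(G)$. In view of Corollary \ref{half} and \eqref{local}, it remains to show that this function is constant on each $\calO_\ell$-block $B$, for $\ell\in S$.

Suppose that it is not. Fix $\Omega_0\in B$ and put $a=f(\Phi)(\Omega_0)$. Among the numbers $f(\Phi)(\Omega)-a$ with $\Omega\in B$, let $b$ be one of smallest valuation. Set
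$$
\Psi=b^{-1}(\Phi-a\delta)\star\calE_B.
$$
Then $f(\Psi)$ is $\calO_\ell$-valued, and it takes both values $0$ and $1$ on $B$.

For an $\ell$-element $s$ we have $G_S(s)\subset G_\ell(s)$, so $(\Phi-a\delta)\star O_s$ is supported on $G_\ell(s)$. By Corollary \ref{half} for the set $\{\ell\}$, the same holds for $\Psi\star O_s$. Proposition \ref{criterion}, applied to $\{\ell\}$ and $R=\calO_\ell$, shows that $\Psi$ is $\calO_\ell$-integral.

Let $P(x)=\prod(x-v)$, where $v$ runs over the values of $f(\Psi)$ on $B$ which are not units of $\calO_\ell$. Let $Q(x)$ be the same product over the values which are units. The resultant of $P$ and $Q$ is a unit, so $P_1P+Q_1Q=1$ for some $P_1,Q_1\in\calO_\ell[x]$. Then $(P_1P)(\Psi)\star\calE_B$ is $\calO_\ell$-integral. It is the projector to the set of those $\Omega\in B$ at which $f(\Psi)$ is a unit. This set is neither empty nor all of $B$, which contradicts the minimality of $B$. \qed

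\subsection{Proof of Corollary \ref{char}}
Let $B$ be an $S$-block. The idempotent $\check\calE_B$ is $R_S$-integral, so it commutes with $1_{G_S(1)}$. Hence, for $\pi\in\Irr(G)$ with character $\ch_\pi$, it acts on $1_{G_S(1)}\ch_\pi$ by the scalar $f(\calE_B)(\pi)$. This distribution is non-zero, because $\ch_\pi(e_N)>0$ for small $N$. So the line which it spans determines whether $\pi$ belongs to $B$. \qed

\section{Proof of Theorem \ref{tunip}}

\subsection{Types for $GL_n$}\label{types}
Let $G=GL_n(F)$ and $\ell\neq p$. Reduction modulo $\ell$ is taken with respect to $\calO_\ell$. Every component contains an $\calO_\ell$-integral irreducible representation, since a cuspidal representation whose central character has finite order is integral. We need two known results.

\smallskip
1) (\cite{Helm}.) The irreducible constituents of the reductions of the integral irreducible representations in a given $\calO_\ell$-block all have the same inertial supercuspidal support.

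2) (\cite{SS}; over $\CC$ this goes back to \cite{SZ}.) Let $\Omega\in\calC(G)$. There exist a compact open subgroup $J$, an open normal pro-$p$ subgroup $J^1\subset J$, and a representation $\kappa$ of $J$ which is irreducible on $J^1$, with the following properties. The group $\Gamma=J/J^1$ is a product of general linear groups over finite extensions of $\FF_q$. Let $k$ be $\CC$ or $\overline{\FF}_\ell$; in the second case replace $\kappa$ by its reduction. Let $\mathbf K(\pi)$ be the representation of $\Gamma$ on $\Hom_{J^1}(\kappa,\pi)$, and let $c$ be a supercuspidal support for $\Gamma$ over $k$. Then the irreducible $k$-representations $\pi$ for which $\mathbf K(\pi)$ has a constituent with supercuspidal support $c$ are exactly those having one particular inertial supercuspidal support. For $k=\CC$, the component $\Omega$ arises in this way from some $c$.

\smallskip
Over $\CC$, the supercuspidal supports for $\Gamma$ correspond to the semisimple classes $t$ of $\Gamma$, and the irreducible representations with a given support form the Lusztig series of $t$. Let $\Omega(t)$ be the component attached to $t$ by 2).

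\begin{Lem}\label{link}
Every component $\Omega'$ in the $\calO_\ell$-block of $\Omega(t)$ has the form $\Omega(t')$, where $t'_{\ell'}$ is conjugate to $t_{\ell'}$.
\end{Lem}

\begin{proof}
Choose integral irreducible representations $\pi\in\Omega(t)$ and $\pi'\in\Omega'$, and a constituent $\tau$ of $\mathbf K(\pi)$ in the series of $t$. Let $c$ be the supercuspidal support of a constituent of the reduction of $\tau$. Since $J^1$ is pro-$p$, the functor $\mathbf K$ is exact and commutes with reduction. By 1), and by 2) over $\overline{\FF}_\ell$, there is a constituent $\tau'$ of $\mathbf K(\pi')$ whose reduction also has a constituent with supercuspidal support $c$. If $\tau'$ lies in the series of $t'$, then $\Omega'=\Omega(t')$. By \cite{BM}, the union of the series with a given $\ell'$-part is a union of $\ell$-blocks of $\Gamma$. These unions are compatible with parabolic induction, so $c$ determines the class of $t_{\ell'}$, and likewise that of $t'_{\ell'}$.
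\end{proof}

\subsection{Proof of part (1)}
One direction is contained in Theorem \ref{main}. For the other, let $\Phi$ be supported on $G_S(1)$. Then $f(\Phi)$ is constant on components. Fix $\ell\in S$ and data $(J,\kappa)$ as in \ref{types}. By \eqref{local} and Lemma \ref{link}, it is enough to show that $f(\Phi)$ has the same value on $\Omega(t)$ and on $\Omega(t_{\ell'})$.

Let $\tau$ be irreducible in the series of $t$, and let $\chi_\kappa$, $\chi_\tau$ be the characters of $\kappa$, $\tau$, extended by zero to $G$. All irreducible quotients of the finitely generated representation $\ind_J^G(\kappa\otimes\tau)$ lie in $\Omega(t)$. So $\Phi$ acts on it by the scalar $f(\Phi)(\Omega(t))$. The left ideal of $\calH$ generated by $\check\chi_\kappa\check\chi_\tau$ is a sum of copies of this representation. Evaluating $\Phi\star(\check\chi_\kappa\check\chi_\tau)$ at $1$, we find
$$
\Phi(\chi_\kappa\chi_\tau)=f(\Phi)(\Omega(t))\,\chi_\kappa(1)\chi_\tau(1).
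$$
Let $R_T^\theta$ be a Deligne--Lusztig character of $\Gamma$ with $(T,\theta)$ corresponding to $t$. Its constituents lie in the series of $t$, so by linearity
\begin{equation}\label{DL}
\Phi(\chi_\kappa R_T^\theta)=f(\Phi)(\Omega(t))\,\chi_\kappa(1)R_T^\theta(1).
\end{equation}
The pair $(T,\theta_{\ell'})$ corresponds to $t_{\ell'}$. By the character formula \cite[Theorem 4.2]{DL}, the functions $R_T^\theta$ and $R_T^{\theta_{\ell'}}$ agree on elements of order prime to $\ell$. Since $\Phi$ is supported on $G_\ell(1)$, the left side of \eqref{DL} does not change when $\theta$ is replaced by $\theta_{\ell'}$. Neither does the non-zero number $R_T^\theta(1)$. Hence $f(\Phi)(\Omega(t))=f(\Phi)(\Omega(t_{\ell'}))$. \qed

\subsection{Cuspidal functions with unipotent support}
Now let $G\neq1$ be semisimple, simply connected and unramified. Let $K$ be a hyperspecial subgroup, $N$ its pro-$p$ radical, and $\Gamma=K/N$. We regard functions on $\Gamma$ as elements of $\calH$ supported on $K$. An element of $K$ is topologically unipotent exactly when its image in $\Gamma$ is unipotent.

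\begin{Prop}\label{cusp}
Suppose that some non-zero linear combination $\phi=\sum a_\chi\chi$ of irreducible cuspidal characters of $\Gamma$ is supported on unipotent elements. Then $\calZ_{tunip}(G)$ is not closed under convolution.
\end{Prop}

\begin{proof}
For cuspidal $\chi$, the representation $\pi_\chi=\ind_K^G\chi$ is irreducible and supercuspidal \cite[Proposition 6.6]{MP}. By Mackey's formula and cuspidality, $\pi_\chi^N$ has character $\chi$. In particular the $\pi_\chi$ are pairwise non-isomorphic. Let $\ch_\chi$ be the character of $\pi_\chi$ and $d_\chi>0$ its formal degree. Since $G$ has finite center, $d_\chi\ch_\chi$ is the projector to the component $\{\pi_\chi^\vee\}$. So the distributions
$$
\Phi_1=\sum a_\chi\ch_\chi,\qquad\Phi_2=\sum\overline{a_\chi}\ch_\chi
$$
lie in $\calZ(G)$, and $\Phi_1\star\Phi_2=\sum|a_\chi|^2d_\chi^{-1}\ch_\chi$.

The formula for an induced character reads
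$$
\Phi_1(h)=\sum_{x\in G/K}\int_Kh(xkx^{-1})\phi(k)\,dk.
$$
The sum is finite because the operators $\pi_\chi(h)$ have finite rank. Hence $\Phi_1\in\calZ_{tunip}(G)$. The same argument with the function $\gamma\mapsto\overline{\phi(\gamma^{-1})}$ gives $\Phi_2\in\calZ_{tunip}(G)$.

Let $\st$ be the Steinberg character of $\Gamma$ and put $h=\st-\st(1)1_N$. As $\st$ vanishes on non-trivial unipotent elements, $h$ vanishes on all topologically unipotent elements of $G$. On the other hand, $\st$ is real, irreducible and not cuspidal. So for each cuspidal $\chi$,
$$
\ch_\chi(h)=\vol(N)\sum_{\gamma\in\Gamma}h(\gamma)\chi(\gamma)=-\vol(N)\st(1)\chi(1)<0.
$$
Thus $(\Phi_1\star\Phi_2)(h)<0$, and $\Phi_1\star\Phi_2\notin\calZ_{tunip}(G)$.
\end{proof}

\subsection{Proof of part (2)}
Here $\Gamma=SU_n(\FF_q)$, and we have to produce a function $\phi$ as in Proposition \ref{cusp}. It will be the characteristic function of one of Lusztig's cuspidal local systems \cite{Lu}. The point to check is that all its irreducible constituents are cuspidal characters.

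Put $\widetilde\Gamma=U_n(\FF_q)$. The determinant identifies $\widetilde\Gamma/\Gamma$ with a cyclic group of order $q+1$. Let $\omega$ be a character of order $n$ of this group, and let $u\in\Gamma$ be regular unipotent. An element of $\widetilde\Gamma$ commuting with $u$ is a polynomial in $u$, hence the product of a scalar in $\widetilde\Gamma$ and a unipotent element. So $\omega$ is trivial on it. We can therefore define
$$
\phi(xux^{-1})=\omega(x)\qquad(x\in\widetilde\Gamma),
$$
and $\phi=0$ on the rest of $\Gamma$. This is a non-zero class function on $\Gamma$ with unipotent support, and conjugation by $x\in\widetilde\Gamma$ multiplies it by $\omega(x)$.

Let $\chi$ be an irreducible character of $\Gamma$ with $\langle\phi,\chi\rangle\neq0$. If $x\in\widetilde\Gamma$ fixes $\chi$, then $\langle\phi,\chi\rangle=\omega(x)\langle\phi,\chi\rangle$. So the stabilizer of $\chi$ lies in the kernel of $\omega$. By Clifford theory, an irreducible character $\widetilde\chi$ of $\widetilde\Gamma$ lying over $\chi$ is induced from this stabilizer. Hence $\omega\widetilde\chi=\widetilde\chi$.

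Let $t\in U_n(\FF_q)$ be a semisimple element whose Lusztig series contains $\widetilde\chi$. Twisting by $\omega$ multiplies $t$ by a scalar $\zeta$ of order $n$, so $t$ is conjugate to $\zeta t$. The $n$ eigenvalues of $t$ therefore form a coset of $\langle\zeta\rangle$, and the centralizer of $t$ is a maximal torus.

Frobenius permutes these eigenvalues by $x\mapsto x^{-q}$. Since $\zeta^{-q}=\zeta$, it acts on the coset by a translation. Its orbits have a common length $m$ dividing $n$, so $m$ is odd. The torus is thus a product of copies of the restriction of scalars of $U_1$ from $\FF_{q^m}$, and it is anisotropic. The series of $t$ then consists of a single character $\pm R_T^\theta$, with $T$ anisotropic and $\theta$ in general position. This character is cuspidal by \cite[Theorem 8.3]{DL}. So $\widetilde\chi$ is cuspidal, and hence so is $\chi$. Proposition \ref{cusp} now applies. \qed

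\end{document}
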